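# Linear Crossing Families and Plane Paths via Arrangements of Pseudolines

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duality turns extremal questions about the segments spanned by a point set into questions about the crossings of an arrangement of pseudolines. We answer two such questions using levels and sweeps of the dual arrangement.

Every set of $n$ points in general position spans at least $n/504$ pairwise crossing segments. This proves the linear bound conjectured by Aronov et al. (SoCG 1991), for which Pach, Rubin and Tardos had obtained $n/2^{O(\sqrt{\log n})}$. Moreover, every 2-coloring of the segments contains a monochromatic plane path with at least $n/1008$ edges. Here Károlyi, Pach, Tóth and Valtr had obtained $\Omega(n^{2/3})$. Both theorems hold for pseudolinear drawings, and both extend to all graphs of positive edge density. We also draw two conclusions about triangle flip graphs of arrangements.

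## 1 Introduction

An *arrangement of pseudolines* is a finite family of bi-infinite curves in the plane, any two of which meet once and cross there. Our arrangements are *simple*: no point lies on three curves. They are also *marked*: one unbounded cell is chosen as the north cell. A *triangle flip* reverses a triangular cell. Flips are the edges of a graph $\mathbf F_n$ on the arrangements of $n$ pseudolines.

Alves Radtke, Felsner, Obenaus, Roch, Scheucher and Vogtenhuber [2] proved that $\mathbf F_n$ is $(n-2)$-connected for large $n$. Their proof uses sets of triangles that can be flipped independently. How many such triangles can one additional pseudoline form? If we may discard pseudolines, the best situation is a subarrangement of $2t$ pseudolines which the new one meets in $t$ pairs, forming a triangle with each pair. Under duality, $t$ pairwise crossing segments give this situation. This leads to an old problem of combinatorial geometry.

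A *geometric graph* has points in general position as vertices and segments as edges. More generally, a drawing of $K_n$ is *pseudolinear* if its edges extend to pseudolines, and a *pseudolinear graph* is a subgraph of such a drawing. A *crossing family* is a set of edges any two of which cross in their interiors.

Aronov, Erdős, Goddard, Kleitman, Klugerman, Pach and Schulman [3] found a crossing family of size $\Omega(\sqrt n)$ in every complete geometric graph. They expected much more.

**Conjecture 1** ([3]). *Every complete geometric graph on $n$ vertices contains a crossing family of size $\Omega(n)$.*

The strongest earlier lower bound we know is $n/2^{O(\sqrt{\log n})}$, due to Pach, Rubin and Tardos [14]. Aichholzer, Kynčl, Scheucher, Vogtenhuber and Valtr [1] constructed point sets with no crossing family larger than $8\lceil n/41\rceil$. Our first main result proves the conjecture.

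**Theorem 1.** *Every complete geometric or pseudolinear graph on $n\ge2$ vertices contains a crossing family of size at least $n/504$.*

Bose, Hurtado, Rivera-Campo and Wood [4] asked whether every complete geometric graph can be partitioned into $(1-\varepsilon)n$ plane subgraphs, for a fixed $\varepsilon>0$. Dumitrescu and Pach [5] confirmed this for dense point sets. It is shown in [4] that a crossing family of size $t$ yields a partition into $n-t$ plane trees. Theorem 1 therefore answers the question in general.

**Corollary 2.** *The edges of every complete geometric graph on $n\geq 2$ vertices can be partitioned into at most $\frac{503}{504}n$ plane trees.*

The second problem concerns plane subgraphs of edge-colored drawings. Károlyi, Pach, Tóth and Valtr [10] proved that every 2-colored complete geometric graph has a monochromatic plane path of length $\Omega(n^{2/3})$. For points in convex position the bound is linear. The general case was left open.

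**Question 1.** *Does every 2-colored complete geometric graph on $n$ vertices contain a monochromatic plane path of length $\Omega(n)$?*

The answer is yes. It extends to *caterpillars*, the trees in which one path meets every edge.

**Theorem 3.** *Color the edges of a complete geometric or pseudolinear graph on $n\ge2$ vertices with two colors. Then one color contains a plane copy of every caterpillar with at most $\lceil n/1008\rceil$ edges.*

Up to the constants, both theorems only need positive edge density. Two edges *avoid* each other if they are opposite sides of a convex quadrilateral.

**Theorem 4.** *There is a constant $C$ such that, for every $t\ge1$, every geometric graph with $n$ vertices and more than $Ct^{1/3}n^{5/3}$ edges contains*

*(a) $t$ pairwise crossing edges,*

*(b) $t$ pairwise avoiding edges, and*

*(c) a plane copy of every caterpillar with $t$ edges.*

*The same holds for pseudolinear graphs with more than $5t^{1/6}n^{11/6}$ edges.*

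Thus $\delta n^2$ edges force all three structures with $t=\Omega(\delta^3n)$ in a geometric graph. For fixed $\delta$, the bound for (a) in [14] is $n^{1-o(1)}$. In (c) no other connected graphs are possible: if all edges run between two disjoint arcs of a circle, then every connected plane subgraph is a caterpillar.

For flips, the proof of Theorem 1 gives the following.

**Proposition 5.** *Every arrangement of $n\ge2$ pseudolines has a subarrangement of $2t$ pseudolines, with $t\ge n/504$, whose extensions by one pseudoline contain a $t$-dimensional cube of $\mathbf F_{2t+1}$.*

In [2] it is asked what can be said about the mixing time of the lazy random walk on $\mathbf F_n$. We do not decide whether it is polynomial. Our partition lemma does give a lower bound well above the cubic diameter.

**Proposition 6.** *The lazy random walk on $\mathbf F_n$ has relaxation time and mixing time $\Omega(n^5)$.*

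Several ingredients come from earlier work. Pach, Rubin and Tardos [14] introduced pairs of separated sets in which few lines spanned by one set pass through the other. We find such pairs with Willard's partition [18]. The link between halving edges and crossing families is due to Pach and Solymosi [15]. Our sweep for caterpillars is modeled on an argument of Perles for points in convex position (see [10]). The new step in both proofs is to show that each offending line costs at most two edges in total. This makes the recursion of [14], and its loss, unnecessary.

**Outline.** Section 2 sets up the dual arrangement and proves the partition lemma. Section 3 treats crossing families, Section 4 plane caterpillars, and Section 5 dense graphs. Section 6 returns to flip graphs. Section 7 collects open problems.

## 2 Preliminaries

**Configurations.** A *configuration* is a finite set $P$ together with continuous functions $h_p:\mathbb R\to\mathbb R$, for $p\in P$, such that

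- $h_p(\theta+\pi)=-h_p(\theta)$ for all $\theta$,
- any two functions agree at exactly one $\theta\in[0,\pi)$, and
- no three functions agree at any $\theta$.

We identify $p$ with the graph of $h_p$ and call it a *curve*. Two curves cross where they meet. The points $(\theta,y)$ and $(\theta+\pi,-y)$ are *twins*. Passing to the twin exchanges the curves above a point with those below it.

A *window* is an interval of length $\pi$ with no crossing at its ends. Over a window, the curves form an arrangement of pseudolines whose north cell is the top cell. Conversely, every marked arrangement can be drawn as a wiring diagram [7], and so gives a configuration.

A planar point set in general position gives the configuration $h_p(\theta)=\langle p,u_\theta\rangle$, where $u_\theta=(\cos\theta,\sin\theta)$. The point $(\theta,y)$ stands for the line $\{x:\langle x,u_\theta\rangle=y\}$. The curves above and below it are the points on the two sides of this line.

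An *edge* is a pair $pq$ of curves. We identify it with their crossing. An edge *splits* a disjoint edge $rs$ if its crossing lies between the curves $r$ and $s$. For point sets this says that the line $pq$ separates $r$ from $s$. Hence two disjoint edges *cross* if each splits the other, and they *avoid* each other if neither does. Edges with a common vertex never cross.

Pseudolinear drawings of $K_n$ are described by configurations in the same way [8]. From now on we work with configurations.

**Separated pairs.** A point *stabs* a set of curves if the set has a curve strictly above it and a curve strictly below it. Nonempty sets $A,B\subseteq P$ are *separated* if some point has all of $A$ strictly on one side and all of $B$ strictly on the other. For such a pair let

$$I(A,B)=\#\{\text{edges within }A\text{ that stab }B\}+\#\{\text{edges within }B\text{ that stab }A\}.$$

Edges with one curve in $A$ and one in $B$ are *mixed*.

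When studying a separated pair we ignore all other curves. We use a window at whose left end all of $A$ lies above all of $B$. It is obtained by starting near a separating point or its twin. At every mixed crossing, the curve from $A$ then passes from above to below the curve from $B$.

The *levels* $f_1\le\dots\le f_{|A|}$ of $A$ are obtained by sorting the values $h_a(\theta)$ for each $\theta$. Let $g_1\le\dots\le g_{|B|}$ be the levels of $B$.

**Lemma 7.** *For all $i$ and $j$, the levels $f_i$ and $g_j$ meet in exactly one point $v_{i,j}$ of the window. We have $f_i>g_j$ before it and $f_i<g_j$ after it. The points $v_{i,j}$ are the mixed crossings, each listed once.*

*Proof.* The difference $f_i-g_j$ is positive at the left end and negative at the right end. A zero is a mixed crossing $ab$. No third curve passes through it, so nearby $f_i=h_a$ and $g_j=h_b$. Thus the sign changes from positive to negative at every zero, and there is exactly one zero. A mixed crossing with $i-1$ curves of $A$ and $j-1$ curves of $B$ below it is $v_{i,j}$. ∎

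Changing the north cell exchanges crossing and avoiding.

**Lemma 8.** *Let $A$ and $B$ be separated. There is a second configuration on $A\cup B$ in which they are separated, $I(A,B)$ is unchanged, and a mixed edge splits a disjoint mixed edge exactly if it did not before.*

*Proof.* Consider the arrangement over the window. Take as the new north cell the unbounded cell between $A$ and $B$ on the left, and redraw the arrangement as a wiring diagram. This exchanges the upper and lower side of every curve of $A$, and of no curve of $B$. The claims on stabbing and splitting follow. Any point of the old north cell separates $A$ from $B$. ∎

We call this the *turned* configuration.

**Partitions.** The next lemma is Willard's construction [18]. We include a proof that is valid for all configurations.

**Lemma 9.** *A configuration of $6^jk$ curves can be partitioned into $6^j$ pairwise separated parts of size $k$ such that every point stabs at most $4^j$ parts. Summing over the unordered pairs of parts,*

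$$\sum I(A,B)\le(4^j-1)\,6^j\binom k2. \tag{1}$$

*Proof.* Two points lying on no curve divide the curves into four classes, according to the sides on which they pass. We claim that no third point stabs all four classes. Otherwise all eight patterns of sides occur at the three points. Pass to twins so that the three abscissas lie in $[0,\pi)$, and order the points from left to right. One curve passes above, below, above, and another passes below, above, below. These two curves meet twice in $[0,\pi)$, a contradiction.

Now let $j=1$. Choose a point $z_0$ with $3k$ curves above it and $3k$ below it, and call these sets $L$ and $R$. By Lemma 7, a point $z_1$ just above $v_{k,k}$ has exactly $k$ curves of each set below it. Call these subsets $L_1$ and $R_1$, and their complements $L'$ and $R'$. In the same way, a point $z_2$ bisects $L'$ into $L_2,L_3$ and $R'$ into $R_2,R_3$. Any two of the six parts are separated by $z_0$, $z_1$ or $z_2$.

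A point that stabs both $L_1$ and $R_1$ fails to stab $L'$ or $R'$, by the claim for $z_0,z_1$. So it stabs at most four parts. Any other point stabs at most one of $L_1,R_1$ and, by the claim for $z_0,z_2$, at most three of the remaining parts. This settles $j=1$. The general case follows by subdividing each part repeatedly.

For (1), let $v$ be an edge within a part $A$. A point near $v$ between its two curves stabs $A$, and also every other part stabbed by $v$. Hence $v$ stabs at most $4^j-1$ other parts. ∎

**Corollary 10.** *Every configuration of $n\ge36$ curves contains separated sets $A,B$ of size $k=\lfloor n/36\rfloor$ with $I(A,B)\le\frac37k(k-1)$.*

*Proof.* Apply Lemma 9 with $j=2$ to any $36k$ curves. The sum in (1) has $630$ terms and is at most $270\,k(k-1)$. ∎

## 3 Crossing Families

In this section we show that, after discarding at most $2I(A,B)$ edges, the mixed edges of a separated pair split into fewer than $|A|+|B|$ crossing families.

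**Lemma 11.** *Let $A$ and $B$ be separated, and let $E$ be a set of mixed edges with*

$$|E|>2I(A,B)+(t-1)(|A|+|B|).$$

*Then $E$ contains $t$ pairwise crossing edges. It also contains $t$ pairwise avoiding edges.*

*Proof.* For $2\le s\le|A|+|B|$, consider the *diagonal* $D_s=\{v_{i,j}:i+j=s\}$. We join its points by a path $\gamma_s$ running from left to right. If $D_s$ has only one point, the path is that point.

Let $v_{i,j}$ and $v_{i+1,j-1}$ both belong to $D_s$. At the abscissa of $v_{i,j}$ we have $f_{i+1}>f_i=g_j>g_{j-1}$. By Lemma 7, the point $v_{i+1,j-1}$ therefore lies further right, and strictly between the two abscissas

$$f_i<g_j\qquad\text{and}\qquad g_{j-1}<f_{i+1}. \tag{2}$$

On this interval put

$$\ell=\max(f_i,g_{j-1}),\qquad u=\min(f_{i+1},g_j),\qquad \gamma_s=\tfrac12(\ell+u).$$

By (2) we have $\ell\le u$. This piece of $\gamma_s$ runs from $v_{i,j}$ to $v_{i+1,j-1}$.

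No curve lies strictly between $\ell$ and $u$. So in the interior of the piece, $\gamma_s$ meets a curve only where $\ell=u$. Call such a point a *pinch*. By (2), at a pinch we have either

$$g_{j-1}<f_i=\gamma_s=f_{i+1}<g_j\qquad\text{or}\qquad f_i<g_{j-1}=\gamma_s=g_j<f_{i+1}.$$

A pinch is thus an edge within $A$ that stabs $B$, or an edge within $B$ that stabs $A$. It has exactly $s-2$ curves below it, so it belongs to only one of the paths. Hence all paths together have at most $I(A,B)$ pinches.

Call a point of $D_s$ *clean* if neither of its two curves meets $\gamma_s$ anywhere else.

**Claim 1.** *At most $2I(A,B)$ mixed crossings are not clean.*

Say that a curve crosses $\gamma_s$ *forward* if it belongs to $A$ and passes from above to below, or belongs to $B$ and passes from below to above. Crossings in the opposite direction are *backward*.

At a point of $D_s$ both curves cross forward. At the two ends of $\gamma_s$ this refers to the side on which the path exists. Near a pinch, $\gamma_s$ is the average of two crossing curves from the same set. So exactly one of them crosses backward there, and the other crosses forward.

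Along a fixed curve, forward and backward crossings alternate. A curve with no backward crossing therefore meets $\gamma_s$ at most once. A curve with $w\ge1$ backward crossings contains at most $w+1\le2w$ points of $D_s$. Every point of $D_s$ that is not clean lies on a curve of the second kind. So there are at most twice as many such points as pinches of $\gamma_s$. Summing over $s$ proves the claim. ◁

**Claim 2.** *Two clean points of the same diagonal are crossing edges.*

Let the points be $ab$ and $a'b'$, from left to right, with $a,a'\in A$. Cleanness implies that the four curves are distinct. To the right of $ab$, the curve $a$ stays below $\gamma_s$ and the curve $b$ stays above it. Thus $a'b'$ splits $ab$. To the left of $a'b'$, the curve $a'$ stays above $\gamma_s$ and $b'$ stays below it. Thus $ab$ splits $a'b'$. ◁

By Claim 1, more than $(t-1)(|A|+|B|)$ edges of $E$ are clean. There are fewer than $|A|+|B|$ diagonals, so one diagonal contains $t$ of them. They cross pairwise by Claim 2.

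Applying this to the turned configuration of Lemma 8 gives $t$ edges of $E$ that avoid each other in the original one. ∎

### 3.1 Proof of Theorem 1: Crossing families of linear size

For $n<36$ a single edge suffices. Otherwise take $A$, $B$ and $k$ from Corollary 10, and let $E$ consist of all $k^2$ mixed edges. Then

$$\frac{|E|-2I(A,B)}{|A|+|B|}\ \ge\ \frac{k^2-\frac67k(k-1)}{2k}=\frac{k+6}{14}>\frac n{504}.$$

Lemma 11 applies with $t=\lceil n/504\rceil$. ∎

## 4 Plane Caterpillars

A crossing family survives the loss of an edge, but a path does not. We therefore sweep the arrangement and maintain caterpillars that can be rebuilt to avoid any given set of vertices, at a cost of one edge per vertex.

**Lemma 12.** *Let $A$ and $B$ be separated, and let $E$ be a set of mixed edges with*

$$|E|>I(A,B)+(t-1)(|A|+|B|).$$

*Then $E$ contains a plane copy of every caterpillar $T$ with $t$ edges.*

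*Proof.* Build $T$ by walking along its spine, adding all legs at a vertex before the next spine edge. This gives trees $T_0\subset\dots\subset T_t=T$ and *active* vertices $x_0,\dots,x_t$ with the following properties. The tree $T_0$ is the vertex $x_0$. The tree $T_j$ arises by attaching a new leaf at $x_{j-1}$, and $x_j$ is one of the two ends of the new edge.

We work in the turned configuration. Call a copy of $T_j$ in $E$ *good* if each of its edges splits all earlier edges disjoint from it. In the original configuration, no edge of a good copy splits an earlier one, so the copy is plane. It suffices to find a good copy of $T$.

Sweep the window from left to right. At each moment, let $H_p$ consist of the curves of $A$ below $p$ and the curves of $B$ above $p$. This set changes only at crossings on $p$:

- Just before a mixed crossing $pq$, the sets $H_p$ and $H_q$ are the same set $H$, which contains neither $p$ nor $q$. Just after it, $H_p=H\cup\{q\}$ and $H_q=H\cup\{p\}$. The edge $pq$ splits every mixed edge within $H$.
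- At a crossing within $A$ or within $B$, one of the two curves gains the other in its set, and one loses the other.

Each curve $p$ has a counter $c_p$, initially zero. At a crossing in $E$, we increase the smaller of the two counters by one, breaking ties arbitrarily. Whenever $H_p$ loses an element, we decrease $c_p$ by one unless it is zero.

**Claim 3.** *At all times the following holds for every curve $p$, every $U\subseteq H_p$ and every $j$ with $0\le j\le\min(t,c_p-|U|)$. There is a good copy of $T_j$ whose active vertex is $p$ and whose other vertices lie in $H_p\setminus U$.*

The statement is trivial for $j=0$, so it holds initially. Suppose that $H_p$ gains an element $q$ while $c_p$ stays the same. Then we use the old statement for $U\setminus\{q\}$. If $H_p$ loses $q$, we use the old statement for $U\cup\{q\}$.

It remains to consider a crossing $pq\in E$ at which the counter of $p$ increases. Write $c_p\le c_q$ for the old values. Let $U\subseteq H\cup\{q\}$ and $1\le j\le\min(t,c_p+1-|U|)$.

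If $q\in U$, then $j\le c_p-|U\setminus\{q\}|$, and an old copy at $p$ works.

If $q\notin U$, then $j-1\le c_p-|U|\le c_q-|U|$. So there are good copies of $T_{j-1}$ with active vertex $p$ and with active vertex $q$, whose other vertices lie in $H\setminus U$. If $x_j=x_{j-1}$, take the copy at $p$ and attach $q$. Otherwise take the copy at $q$ and attach $p$. Every earlier edge disjoint from $pq$ lies within $H$, and is therefore split by $pq$. The new copy has the required properties. ◁

Record each counter just after the last mixed crossing on its curve. Before the first mixed crossing on a curve, its counter is zero. So every decrease that affects a recorded value happens between the first and the last mixed crossing on that curve. There the curve has crossed some but not all curves of the other set. Hence the crossing that causes the decrease is counted by $I(A,B)$, and it causes only one decrease.

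The recorded values therefore sum to at least $|E|-I(A,B)$, and one of them is at least $t$. Claim 3 with $U=\emptyset$ gives a good copy of $T$. ∎

### 4.1 Proof of Theorem 3: Monochromatic caterpillars

For $n<36$ a single edge suffices. Otherwise take $A$, $B$ and $k$ from Corollary 10. Let $E$ be the larger color class among the mixed edges. Then

$$\frac{|E|-I(A,B)}{|A|+|B|}\ \ge\ \frac{\frac12k^2-\frac37k(k-1)}{2k}=\frac{k+6}{28}>\frac n{1008}.$$

Lemma 12 applies for every $t\le\lceil n/1008\rceil$. ∎

## 5 Proof of Theorem 4: Dense Graphs

Let $G$ have $n$ vertices and $m$ edges, and suppose that one of (a), (b) and (c) fails. We may assume $t\le n$, since otherwise both thresholds exceed $\binom n2$ for $C\geq 1$. By Lemmas 11 and 12, the number of edges of $G$ between separated sets satisfies

$$e(A,B)\le2I(A,B)+t(|A|+|B|). \tag{3}$$

**Pseudolinear graphs.** Choose $j\ge0$ with $9^j\le n/t<9^{j+1}$. Put $M=6^j$ and $k=\lfloor n/M\rfloor$. Set aside fewer than $M$ vertices and partition the remaining $Mk$ by Lemma 9. We count the edges at the vertices set aside, the edges within parts, and the edges between parts. By (1) and (3),

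$$m\le Mn+M\binom k2+2(4^j-1)M\binom k2+tkM^2\le2t\,6^jn+\Big(\frac23\Big)^jn^2\le3\Big(\frac23\Big)^jn^2.$$

Since $(2/3)^j\le9^{-j/6}<(9t/n)^{1/6}$, we obtain $m<5t^{1/6}n^{11/6}$.

**Geometric graphs.** Here we use Matoušek's partition theorem [13]. For $2\le k<n$, it partitions $n$ points in the plane into classes $P_i$ with $k\le|P_i|<2k$. Each class lies in a relatively open simplex $\Delta_i$, and every line crosses $O(\sqrt{n/k})$ of these simplices. To cross means to meet without containing.

Take $k=\lceil3t^{2/3}n^{1/3}\rceil$. If $k\ge n$, then $t\ge n/8$ and there is nothing to prove. Since $k\ge3$, each $\Delta_i$ is an open triangle, possibly unbounded.

Associate with each triangle its side lines and one further line meeting it. If $\Delta_i$ and $\Delta_j$ intersect, then either a side line of $\Delta_i$ crosses $\Delta_j$, or $\Delta_j\subseteq\Delta_i$. In the second case the further line of $\Delta_j$ crosses $\Delta_i$. Hence only $O((n/k)^{3/2})$ pairs of triangles intersect. The corresponding pairs of classes carry $O(n^{3/2}k^{1/2})$ edges. All other pairs of classes are separated.

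Fewer than $nk$ pairs of points lie in a common class. The line through such a pair stabs $O(\sqrt{n/k})$ classes. So the values $I(P_i,P_j)$ sum to $O(n^{3/2}k^{1/2})$. Summing (3) over the separated pairs now gives

$$m=O\big(n^{3/2}k^{1/2}+tn^2/k\big)=O\big(t^{1/3}n^{5/3}\big).\qquad ∎$$

## 6 Flip Graphs on Arrangements of Pseudolines

### 6.1 Proof of Proposition 5: Cubes of flips

For $n<36$ take $t=1$. Otherwise view the arrangement as a configuration. The proof of Theorem 1 gives $t\ge n/504$ clean points on one path $\gamma_s$. Keep only their $2t$ curves, and the part of $\gamma_s$ between the first and the last of these points.

No mixed crossing of the kept curves lies to the left of this part or to the right of it. So we can continue the path to both ends of the window, midway between the kept curves of $A$ and those of $B$. Its heights at the two ends are opposite. It therefore defines a new pseudoline, which passes through the $t$ crossings and meets the kept curves nowhere else.

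Near each crossing we may push it to either side, creating a triangle. These $2^t$ extensions form a cube in $\mathbf F_{2t+1}$. ∎

### 6.2 Proof of Proposition 6: Mixing time

The walk stays put with probability $1/2$, and otherwise flips a uniformly random triangle. Its stationary distribution $\mu$ is proportional to the degree.

Let $\varphi_i$ be the number of crossings above the $i$-th pseudoline minus the number below it. Rotating the plane by $\pi$ is an automorphism of $\mathbf F_n$ that negates $\varphi_i$, so $\mathbb E_\mu\varphi_i=0$. A flip changes exactly three of the $\varphi_i$, each by $2$. Hence their Dirichlet forms sum to $3$. The variational formula for the spectral gap [11] gives

$$t_{\rm rel}\ge\tfrac13\,\mathbb E_\mu\sum_i\varphi_i^2. \tag{4}$$

Add the line at infinity as pseudoline $0$. Two pseudolines $p,q$ divide the projective plane into two regions. Let $d(p,q)$ be the absolute difference between the numbers of crossings inside them. Then $|\varphi_i|=d(0,i)$.

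Draw the projective arrangement as a configuration. The crossings that split $pq$ are those in one of the two regions. Lemma 9 gives six parts of size $k=\lfloor(n+1)/6\rfloor$. A crossing stabs at most four parts, so it splits at most $k^2$ of the $6\binom k2$ pairs within parts. The average of $d$ over these pairs is therefore at least $(\frac13-o(1))\binom n2$. By the Cauchy–Schwarz inequality, every arrangement satisfies

$$\sum_{p\ne q}d(p,q)^2=\Omega(n^6). \tag{5}$$

Choose uniformly a projective arrangement with labels $0,\dots,n$. Put pseudoline $0$ at infinity, and choose uniformly among the $4n$ choices of north cell and orientation. Every vertex of $\mathbf F_n$ arises in $n!$ ways, so the result is uniform.

Let $\tau$ be the number of projective triangles. The degree in $\mathbf F_n$ is at least $n-2$ by [6], and it is at least $\tau-2n$. For $n\ge6$ it thus lies between $\tau/4$ and $\tau$. Since $\tau$ does not depend on the labels, symmetry and (5) give

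$$\mathbb E_\mu\sum_i\varphi_i^2\ \ge\ \frac{\mathbb E\big[\tau\sum_i d(0,i)^2\big]}{4\,\mathbb E[\tau]}=\frac{\mathbb E\big[\tau\sum_{p\ne q}d(p,q)^2\big]}{4(n+1)\,\mathbb E[\tau]}=\Omega(n^5).$$

Now (4) bounds the relaxation time. The mixing time is at least $(t_{\rm rel}-1)\ln2$ by [11]. ∎

## 7 Conclusion

We showed that crossing families and monochromatic plane paths of linear size always exist, in geometric and in pseudolinear drawings. We did not optimize the constants.

**Question 2.** *What is the largest $c$ such that every $n$ points in general position span $(c-o(1))n$ pairwise crossing segments?*

By Theorem 1 and [1], the answer lies between $1/504$ and $8/41$.

Theorem 4 is of interest for large $t$. For fixed $t$, Valtr [17] bounds the number of edges of a geometric graph without $t$ pairwise crossing edges by $O(n\log n)$. Tóth [16] proves the bound $O(t^2n)$ when $t$ pairwise disjoint edges are excluded. Our method loses only through the term $I(A,B)$ and the partition needed to make it small.

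**Question 3.** *Does Theorem 4 hold with threshold $Ctn$?*

Several problems discussed in [2] have since been settled, among them the complexity of shortest flip paths [12] and Las Vergnas' simplex conjecture [9]. The mixing time has not. Proposition 6 is only a lower bound, and we know no polynomial upper bound.

**Question 4.** *Is the mixing time of the triangle flip walk $n^{5+o(1)}$?*

## References

[1] O. Aichholzer, J. Kynčl, M. Scheucher, B. Vogtenhuber, and P. Valtr, *On crossing-families in planar point sets*, Comput. Geom. 107 (2022).

[2] Y. Alves Radtke, S. Felsner, J. Obenaus, S. Roch, M. Scheucher, and B. Vogtenhuber, *Flip graph connectivity for arrangements of pseudolines and pseudocircles*, Proc. SODA 2024, 4849–4871. arXiv:2310.19711.

[3] B. Aronov, P. Erdős, W. Goddard, D. J. Kleitman, M. Klugerman, J. Pach, and L. J. Schulman, *Crossing families*, Combinatorica 14 (1994), 127–134. Preliminary version in Proc. SoCG 1991.

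[4] P. Bose, F. Hurtado, E. Rivera-Campo, and D. R. Wood, *Partitions of complete geometric graphs into plane trees*, Comput. Geom. 34 (2006), 116–125.

[5] A. Dumitrescu and J. Pach, *Partitioning complete geometric graphs into plane subgraphs*, preprint, 2024.

[6] S. Felsner and K. Kriegel, *Triangles in Euclidean arrangements*, Discrete Comput. Geom. 22 (1999), 429–438.

[7] J. E. Goodman, *Proof of a conjecture of Burr, Grünbaum, and Sloane*, Discrete Math. 32 (1980), 27–35.

[8] J. E. Goodman and R. Pollack, *Semispaces of configurations, cell complexes of arrangements*, J. Combin. Theory Ser. A 37 (1984), 257–293.

[9] Q. Gu and K. Knauer, *Neither simpliciality nor mutation connectivity: conjectures of Las Vergnas and Cordovil–Las Vergnas fail*, arXiv:2609.15850, 2026.

[10] Gy. Károlyi, J. Pach, G. Tóth, and P. Valtr, *Ramsey-type results for geometric graphs, II*, Discrete Comput. Geom. 20 (1998), 375–388.

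[11] D. A. Levin and Y. Peres, *Markov Chains and Mixing Times*, 2nd ed., AMS, 2017.

[12] T. Marc, *Computing distances in braid-move graphs, higher Bruhat orders, and oriented-matroid mutation graphs is NP-hard*, arXiv:2610.03808, 2026.

[13] J. Matoušek, *Efficient partition trees*, Discrete Comput. Geom. 8 (1992), 315–334.

[14] J. Pach, N. Rubin, and G. Tardos, *Planar point sets determine many pairwise crossing segments*, Adv. Math. 386 (2021).

[15] J. Pach and J. Solymosi, *Halving lines and perfect cross-matchings*, Contemp. Math. 223 (1999), 245–249.

[16] G. Tóth, *Note on geometric graphs*, J. Combin. Theory Ser. A 89 (2000), 126–132.

[17] P. Valtr, *On geometric graphs with no $k$ pairwise parallel edges*, Discrete Comput. Geom. 19 (1998), 461–469.

[18] D. E. Willard, *Polygon retrieval*, SIAM J. Comput. 11 (1982), 149–165.
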